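\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\title{Counting Tverberg Partitions of a Planar Point Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a set of $3k+1$ points in the plane. We show that $P$ has at least $(1-o(1))(k!)^2$ partitions into $k+1$ parts whose convex hulls share a point. This is asymptotically best possible, and it proves the planar case of Sierksma's conjecture up to a factor that tends to $1$. The previous lower bounds are roughly the square root of ours. On the way we show that a generic set exceeds the conjectured number by an exponential factor, unless nearly all of its points form three clusters around a common point.
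\end{abstract}

\section{Introduction}

Let $P$ be a set of $n=3k+1$ points in the plane. A \emph{Tverberg partition} of $P$ is an unordered partition into $k+1$ parts whose convex hulls have a common point. We denote the number of these partitions by $T(P)$. By the theorems of Birch~\cite{Birch} and Tverberg~\cite{Tverberg}, $T(P)\geqslant 1$. If $P$ consists of three tiny clouds of $k$ points at the corners of a triangle, and of one point in the middle, then $T(P)=(k!)^2$. Other sets with this number of partitions are given by White~\cite{White} and by Bukh et al.~\cite{BLN}.

In 1979, Sierksma~\cite{Sierksma} conjectured that no set has fewer partitions. More generally, he conjectured that any $(d+1)k+1$ points in $\mathbb{R}^d$ have at least $(k!)^d$ Tverberg partitions; see the survey~\cite{BS}. The case of seven points in the plane was proved by Hell~\cite{HellC}, and again in 2026 by Sober\'on~\cite{Soberon}, who lists it as the only confirmed nontrivial case. Vu\v{c}i\'c and \v{Z}ivaljevi\'c~\cite{VZ} and Hell~\cite{HellP} gave topological lower bounds when $k+1$ is a prime or a prime power, and Blagojevi\'c and Blagojevi\'c~\cite{BB} recently went beyond prime powers. In the plane, Hell~\cite{HellB} showed that $T(P)\geqslant (k-1)!$ for every $k$. To our knowledge, no earlier planar bound exceeds $(k!)^{1+o(1)}$.

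A \emph{centerpoint} of a finite set is a point such that every closed halfplane containing it contains at least a third of the set. Centerpoints always exist, and they form the \emph{center}. To pack plane spanning trees, Biniaz and Garc\'{\i}a~\cite{BG} combined two facts. First, in the radial order around a centerpoint, a step of $n/3$ positions turns by at most $\pi$; Birch used the same order. Second, the center is two-dimensional unless three halfplanes with few points pin it to a single point. We use a quantitative form of this dichotomy. Either the center of a reweighted copy of $P$ is deep, and the radial order leaves room for many partitions, or three halfplanes cut $P$ into three clusters. We also borrow the triangle count of Boros and F\"uredi~\cite{BF} and the idea of matrix scaling~\cite{Sinkhorn}. Our coloring of the clusters comes from tropical convexity, where the analogue of the conjecture was proved by Gaubert and Meunier~\cite{GM}.

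In this paper we show that the minimum of $T(P)$ is $(1-o(1))(k!)^2$, which determines it asymptotically. We do not remove the $o(1)$ term, so the exact inequality $T(P)\geqslant (k!)^2$ remains open. For large $k$ we prove it for all generic sets that are not clustered.

\section{Counting Tverberg Partitions}
\label{count-section}

In this section we prove the lower bound. Disjointness conditions on compact sets are stable, so a small perturbation of $P$ creates no new Tverberg partition. Thus we assume throughout that $P$ is \emph{generic}: no three points are collinear, and no three lines spanned by $P$ meet outside $P$. Indices of clusters and colors are taken modulo $3$.

Three sets $A_1,A_2,A_3$ \emph{surround} a point $z$ if $\det(a-z,a'-z)>0$ for all $i$, all $a\in A_i$ and all $a'\in A_{i+1}$. Equivalently, every triangle $a_1a_2a_3$ with $a_i\in A_i$ is counterclockwise and has $z$ in its interior. In this case the convex hulls of the three sets also surround $z$, and $z\notin\conv(A_i\cup A_{i+1})$. We say that $P$ is \emph{$\varepsilon$-clustered} if three subsets of $P$, each of size at least $(1-\varepsilon)k$, surround some point. The following corollary is a consequence of Theorem~\ref{deep-thr}, whose proof is in Section~\ref{center-section}.

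\begin{corollary}
\label{deep-cor}
For every $\varepsilon>0$ and all sufficiently large $k$, if $P$ is not $\varepsilon$-clustered, then $T(P)\geqslant (k!)^2$.
\end{corollary}

We also use three known results.
\begin{itemize}
\item \emph{Prescribed cuts}~\cite{SZ}. Let $B$ and $C$ be finite sets separated by a line, with $B\cup C$ in general position, and let $1\leqslant h\leqslant\min\{|B|,|C|\}$. Some line, directed from a point of $B$ to a point of $C$, has exactly $h$ points of each set in its closed left side.
\item \emph{The KKM lemma}~\cite{KKM}. Let a disk be covered by closed sets $C_1,C_2,C_3$, and let its boundary be divided into three closed arcs $\Gamma_1,\Gamma_2,\Gamma_3$. If $\Gamma_i\subseteq C_{i+1}\cup C_{i-1}$ and $\Gamma_{i+1}\cap\Gamma_{i-1}\subseteq C_i$ for all $i$, then the three sets have a common point.
\item \emph{Bounded differences}~\cite{McD}. Consider a function of $O(1)$ uniformly random permutations of length $O(k)$ and $O(k)$ coins, all independent. If it changes by $O(1)$ under a transposition or a change of one coin, then it deviates from its mean by more than $\alpha k$ with probability at most $2e^{-\Omega(\alpha^2k)}$.
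\end{itemize}

Fix $q\in(0,1/10)$. Choose $\lambda>0$ sufficiently small in terms of $q$, then $\varepsilon>0$ sufficiently small in terms of $q$ and $\lambda$, and then $k$ large. The constants hidden in $O(\cdot)$ are absolute. By Corollary~\ref{deep-cor} we may assume that sets $S_1^0,S_2^0,S_3^0\subseteq P$, each of size at least $(1-\varepsilon)k$, surround a point $o$. We will construct a random Tverberg partition in which no outcome has probability more than $(1+3q)/(k!)^2$.

\paragraph{The coloring.}
Let $g_i$ be a centerpoint of $S_i^0$, and let $\beta_1,\beta_2,\beta_3$ be the barycentric coordinates with respect to $g_1g_2g_3$. Consider the colorings $\chi\colon P\to\{1,2,3\}$ with classes of sizes $k,k,k+1$, in this order. Choose one that minimizes the number of points $p$ with $\beta_{\chi(p)}(p)\leqslant 0$ and, subject to this, maximizes the product of the positive values $\beta_{\chi(p)}(p)$.

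Let $z$ be interior to $g_1g_2g_3$. A point $p$ \emph{leans toward} a color $j\neq\chi(p)$ at $z$ if $z$ is interior to the triangle $pg_{j+1}g_{j-1}$. Then $\beta_j(p)/\beta_j(z)$ is positive and is strictly the largest of the three ratios $\beta_l(p)/\beta_l(z)$.

\begin{lemma}
\label{acyclic-lem}
Draw an arc $i\to j$ whenever a point of color $i$ leans toward $j$ at $z$. The resulting directed graph on $\{1,2,3\}$ is acyclic.
\end{lemma}
\begin{proof}
Suppose there is a cycle. For each of its arcs $i\to j$, recolor one corresponding point from $i$ to $j$. The class sizes do not change, and all new values $\beta_j(p)$ are positive. If some old value was not positive, the first criterion improves. Otherwise the product increases, because the factors $\beta_l(z)$ cancel along the cycle.
\end{proof}

Let $S_i$ be the set of points of $S_i^0$ that have color $i$. The points outside $S_1\cup S_2\cup S_3$ are \emph{stray}. Every point of $S^0_i\setminus S_i$ leans toward $i$ at $o$, so these points define an acyclic multigraph on the colors. By the sizes of the classes, the indegree and outdegree of each color differ by $O(\varepsilon k)$. Every arc leaves the first color or enters the last color of a topological order. Therefore there are $O(\varepsilon k)$ stray points.

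Take a line through a point of $S_{i+1}$ and a point of $S_{i-1}$ whose closed left side $H_i$ contains exactly $\lceil\lambda k\rceil+1$ points of each of these two sets. The interior of $H_i$ contains $o$ and $S_i$. Put
\[
Z=H_1\cap H_2\cap H_3,\qquad U_i=S_i\setminus(H_{i+1}\cup H_{i-1}).
\]
The points of $U_1\cup U_2\cup U_3$ are \emph{bulk} points, and all other points are \emph{exceptional}. There are at most $7\lambda k$ exceptional points. Hence every closed halfplane containing $g_i$ contains at least $0.3k$ points of $U_i$. In particular, $g_i\in\conv U_i$.

\begin{lemma}
\label{bulk-lem}
Let $z\in Z$.
\begin{enumerate}
\item[$(a)$] The sets $U_1,U_2,U_3$ surround $z$.
\item[$(b)$] Let $z$ be interior to a triangle $pu_{j+1}u_{j+2}$, where $u_l\in U_l$ and $j\neq\chi(p)$. If $p$ does not lean toward $j$ at $z$, then for some $l\in\{j+1,j+2\}$ at least $0.3k$ points $y\in U_l$ satisfy $z\in\conv\{p,u_l,y\}$.
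\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $H_i=\{h_i\geqslant 0\}$ with $h_i$ affine. Take $u_l\in U_l$, and let $(\zeta_l)$ and $(\omega_l)$ be the barycentric coordinates of $z$ and $o$ in $u_1u_2u_3$. All $\omega_l$ are positive. Suppose that $t=\min_l\zeta_l/\omega_l\leqslant 0$, with the minimum attained at $i$. The numbers $\zeta_l-t\omega_l$ are nonnegative, have positive sum, and vanish for $l=i$. Since $h_i(u_l)<0$ for $l\neq i$, we get
\[
0\leqslant h_i(z)-t\,h_i(o)=\sum_{l\neq i}(\zeta_l-t\omega_l)h_i(u_l)<0,
\]
a contradiction.

By (a), we can choose the arguments $\theta(y)$ of the vectors $y-z$ so that
\begin{equation}
\label{angles-eq}
0<\theta(y')-\theta(y)<\pi\qquad\text{for } y\in\conv U_i,\ y'\in\conv U_{i+1}.
\end{equation}
Here, and whenever we use $\theta$, increasing an index by $3$ adds $2\pi$.

(b) The vector $z-p$ has an argument $\varphi\in(\theta(u_{j+1}),\theta(u_{j+2}))$. As $p$ does not lean toward $j$, either $\varphi\leqslant\theta(g_{j+1})$ or $\varphi\geqslant\theta(g_{j+2})$. In the first case every $y\in U_{j+1}$ with $\theta(y)\geqslant\theta(g_{j+1})$ works. These are the points of $U_{j+1}$ in a closed halfplane that contains $g_{j+1}$. The second case is symmetric.
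\end{proof}

Thus $Z$ is a compact convex set with $o$ in its interior, and it lies in the interior of $g_1g_2g_3$.

\paragraph{The random choices.}
A triangle is \emph{rainbow} if its vertices have three different colors. Fix $x\in U_3$, and choose $\tau$ uniformly among the $(k!)^2$ partitions of $P\setminus\{x\}$ into rainbow triangles. The \emph{skeleton} is the set of triangles of $\tau$ that have an exceptional vertex. Such a triangle is \emph{light} if it has exactly one exceptional vertex, and \emph{heavy} otherwise. The \emph{active} points are the exceptional vertices of the light triangles and all vertices of the heavy ones.

Every active point $p$ receives two triples $u(p)=(u_1,u_2,u_3)$ and $u'(p)=(u'_1,u'_2,u'_3)$ in $U_1\times U_2\times U_3$. If $p$ is in a light triangle, the other two vertices of that triangle are entries of $u(p)$. All remaining entries are \emph{private points} of the triangle of $p$. They are drawn uniformly, without repetition over the whole skeleton, from the bulk points of $P\setminus\{x\}$ outside the skeleton. Each draw has at least $k'=(1-O(\lambda))k$ candidates. Finally, and independently, each active point is \emph{doubled} with probability $q$, and each heavy triangle tosses a fair coin.

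Now let $z\in Z$. For an active point $p$, define $X_p$ by the first rule that applies.
\begin{enumerate}
\item If $z=p$, then $X_p=\{p\}$.
\item If $z$ is on a segment $py$, where $y$ is an entry of $u(p)$, or $p$ is doubled and $y$ is an entry of $u'(p)$, then $X_p=\{p,y\}$.
\item If $p$ is doubled and $z\in\conv\{p,u_l,u'_l\}$ for some $l$, then $X_p=\{p,u_l,u_l'\}$.
\item Otherwise, $X_p$ is the triangle $\{p,u_l,u_{l+1}\}$ that contains $z$.
\end{enumerate}
By~\eqref{angles-eq}, the set $X_p$ exists and is unique. We call $p$ \emph{settled} if $X_p$ is a rainbow triangle. Active bulk points are always settled.

Let $p_1p_2p_3$ be a heavy triangle with $\chi(p_i)=i$. If $p_i$ is settled, then $p_i-z$ has a unique argument with
\begin{equation}
\label{settled-eq}
\theta(u_{i+1}(p_i))-\pi<\theta(p_i)<\theta(u_{i-1}(p_i))+\pi .
\end{equation}
If $p_i$ and $p_{i+1}$ are both settled, put $\gamma_i=\theta(p_{i+1})-\theta(p_i)$, and call this pair \emph{open} if $\gamma_i\geqslant\pi$. If $\gamma_i=\pi$, let $Y_i=\{p_i,p_{i+1}\}$. If $\gamma_i>\pi$, then \eqref{angles-eq} and~\eqref{settled-eq} give
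\[
\theta(p_{i+1})-\pi<\theta(u_i(p_{i+1}))<\theta(u_{i+1}(p_i))<\theta(p_i)+\pi .
\]
So each of these two private points completes the pair to a triangle that contains $z$. Let $Y_i$ be the triangle with $u_{i+1}(p_i)$ if the coin shows heads, and the one with $u_i(p_{i+1})$ if it shows tails.

The sets $X_p$, and the sets $Y_i$ of the open pairs, are the \emph{terms} at $z$. Let $e_1,e_2,e_3$ be the standard basis of $\mathbb{Z}^3$, and let $\one=(1,1,1)$. Define
\[
\ex(X)=\sum_{p\in X}e_{\chi(p)}-\one,\qquad F(z)=\sum_{\text{terms }X}\ex(X).
\]
A skeleton triangle is \emph{kept} at $z$ if all its terms are rainbow triangles, and \emph{broken} otherwise.

\begin{lemma}
\label{offspring-lem}
A kept triangle contains $z$. A broken triangle can be replaced by at most three disjoint sets, its \emph{offspring}, with the following properties. They consist of its vertices and private points, and cover its exceptional vertices. Each of them has an exceptional point and contains $z$ in its convex hull. Apart from rainbow triangles, they have the same color patterns as its terms.
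\end{lemma}
\begin{proof}
For a light triangle take $X_p$, which is the triangle itself if it is kept. Consider a heavy triangle. If all its vertices are settled, then $\gamma_1+\gamma_2+\gamma_3=2\pi$. If it is kept, then every $\gamma_i$ is less than $\pi$ and hence positive, so it contains $z$.

Suppose that it is broken. If at most one pair is open, take the set $Y_i$ of that pair, if there is one, and the sets $X_p$ of the exceptional vertices outside that pair.

Otherwise exactly two pairs are open, say $(p_3,p_1)$ and $(p_1,p_2)$. Since $P$ is generic, $\gamma_1$ and $\gamma_3$ are not both equal to $\pi$, so $\gamma_2<0$. With $a=u_1(p_3)$ and $a'=u_1(p_2)$, \eqref{settled-eq} gives
\[
\theta(a)+\pi<\theta(p_3)<\theta(p_2)<\theta(a')+\pi .
\]
Hence $z$ lies in each of the triangles
\[
\{p_2,a,a'\},\quad \{p_2,a,u_2(p_2)\},\quad \{p_3,a,a'\},\quad \{p_3,a',u_3(p_3)\}.
\]
The first two have the two possible color patterns of a triangle $Y_1$, and the last two have those of $Y_3$. If one of $Y_1,Y_3$ is a segment, take it, and replace the other by the listed triangle with the same pattern. If both are triangles, take $Y_1$ and $\{p_3,a,a'\}$ for heads, and take $Y_3$ and $\{p_2,a,a'\}$ for tails. Each of these sets misses a color, so it has an exceptional point by Lemma~\ref{bulk-lem}(a).
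\end{proof}

The offspring of all broken triangles are pairwise disjoint. Since $P$ is generic, the terms that are not triangles are therefore one single point or at most two segments. It follows that
\begin{equation}
\label{sum-eq}
-2\leqslant F_1(z)+F_2(z)+F_3(z)\leqslant 0 .
\end{equation}

\begin{lemma}
\label{lsc-lem}
For every $z_0\in Z$ and all $z\in Z$ close enough to $z_0$, we have $F(z)\geqslant F(z_0)$ in every coordinate.
\end{lemma}
\begin{proof}
We first show that $\ex(X_p(z))\geqslant\ex(X_p(z_0))$. If $X_p(z_0)$ is a triangle, then $z_0$ is interior to it and $X_p(z)=X_p(z_0)$. If $X_p(z_0)=\{p\}$, the claim is clear. Let $X_p(z_0)=\{p,y\}$. The convex hull of $X_p(z)$ contains $z_0$, so $y-z_0$ is in the cone spanned by the vectors $y'-z_0$ with $y'\in X_p(z)\setminus\{p\}$. By~\eqref{angles-eq}, one of these points $y'$ has the color of $y$. This proves the claim.

Next consider a pair $(p_i,p_{i+1})$ of a heavy triangle. It contributes at least $-e_{i-1}$ to $F$, with equality if $\gamma_i=\pi$. If both points are settled at $z_0$, then they remain settled and $\gamma_i$ is continuous, so the contribution does not decrease.

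Otherwise the pair contributes $0$ at $z_0$. If it is open at $z$, charge it to a member $p$ that is not settled at $z_0$, and let $i=\chi(p)$. As $p$ is settled at $z$, we have $\ex(X_p(z))=0$, and $X_p(z_0)$ is a point or a segment. It suffices to show that the pairs charged to $p$ contribute at least $\ex(X_p(z_0))$. If $X_p(z_0)=\{p\}$, this holds because $\ex(\{p\})=-e_{i-1}-e_{i+1}$.

Let $X_p(z_0)=\{p,y\}$. By the first paragraph $\chi(y)\neq i$; by symmetry assume $\chi(y)=i+1$. Then $\ex(X_p(z_0))=-e_{i-1}$, and we only need to show that $(p_{i-1},p)$ is not open at $z$. If it were, \eqref{settled-eq} would give $\theta(u_i(p_{i-1}))<\theta(p)<\theta(u_{i-1}(p))+\pi$. At $z_0$, however, $p-z_0$ has argument $\theta(y)-\pi$. By~\eqref{angles-eq}, this is outside the closure of that interval modulo $2\pi$. So the same holds for the argument of $p-z$, a contradiction.
\end{proof}

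Divide the boundary of $Z$ into the three arcs $\Gamma_i=\{z\in\partial Z: o\in\conv\{z,g_{i+1},g_{i-1}\}\}$.

\begin{lemma}
\label{boundary-lem}
With probability $1-o(1)$, the following holds for all $i$ and all $z\in\Gamma_i$:
\[
F_i(z)\geqslant -O(\varepsilon k)\qquad\text{and}\qquad \min\{F_{i+1}(z),F_{i-1}(z)\}\leqslant -q\lambda^2k/200 .
\]
\end{lemma}
\begin{proof}
Let $z\in\Gamma_3$; the other arcs are symmetric. We have $z\notin\conv(S_1\cup S_2)$, since otherwise $o$ would lie in this hull. So every term without a stray point has a point of color $3$. Only $O(\varepsilon k)$ terms have a stray point, which proves the first inequality.

By Lemma~\ref{acyclic-lem} and symmetry, assume that no point of color $1$ leans toward $2$ at $z$. Among the terms that are triangles without a stray point, let $N$ count those that are not rainbow. Let $N_{113}$ count those with color pattern $113$, and let $N_{33}$ count those with at least two points of color $3$. Put $\kappa=q/10$ and $\Lambda=F_3-\kappa F_1$. The patterns $123$, $223$, $113$, $133$, $233$, $333$ contribute $0$, $\kappa$, $-\kappa$, $1$, $1+\kappa$, $2+\kappa$ to $\Lambda$. Therefore
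\[
\Lambda\geqslant\kappa N-2\kappa N_{113}+(1-\kappa)N_{33}-O(\varepsilon k).
\]

We claim that $\mathbb{E}N_{113}\leqslant(4/q)(\mathbb{E}N_{33}+2)$. A term $Y_3$ has the patterns $113$ and $133$ equally often, because of the coin. Now let $p$ be exceptional and not stray. By symmetry, $u(p)$ and $u'(p)$ form a uniformly random pair of disjoint triples avoiding $x$. Let $E$ be the event that $z$ is interior to $pu_1u_3$.
\begin{itemize}
\item Let $\chi(p)=1$. The pattern $113$ for $X_p$ requires $E$. Given $E$, Lemma~\ref{bulk-lem}(b) shows that, with probability at least $q/4$, $p$ is doubled and $z\in\conv\{p,u_l,u'_l\}$ for some $l$. Necessarily $l=3$, so $X_p$ has pattern $133$ or is a segment.
\item Let $\chi(p)=3$. The pattern $113$ means $X_p=\{p,u_1,u_1'\}$. This requires $E$ or its analogue for $u'(p)$, so it has probability at most $2\Pr(E)$. The pattern $133$ has probability at least $(1-q)\Pr(E)$.
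\end{itemize}
At most two terms are segments, so the claim follows by summation.

The point $z$ is on the boundary of some $H_j$. The interior of $H_j$ contains $S_j$ and at least $\lambda k$ points of each of $S_{j+1}$ and $S_{j-1}$. So at least $\lambda^2k^3/2$ rainbow triangles of $P\setminus\{x\}$ have no stray vertex and miss $z$. Each belongs to $\tau$ with probability $k^{-2}$, and then it is broken. Hence $\mathbb{E}N\geqslant\lambda^2k/2-2$, and $\mathbb{E}\Lambda\geqslant\kappa\lambda^2k/3$.

We apply bounded differences twice. Condition on how $\tau$ groups the exceptional points. The bulk vertices of the skeleton and the private points are then placed by uniformly random injections, and a transposition or a coin changes $\Lambda$ by $O(1)$. The conditional expectation of $\Lambda$ is a sum of bounded functions of the single groups, so it changes by $O(1)$ under a transposition in $\tau$. Thus $\Lambda\geqslant\kappa\lambda^2k/4$, except with exponentially small probability. In that case $F_3\geqslant\kappa\lambda^2k/8$ or $F_1\leqslant-\lambda^2k/8$, and~\eqref{sum-eq} gives the second inequality.

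Finally, the terms at $z$ depend only on the face containing $z$ in the arrangement of the lines spanned by $P$. There are $O(k^4)$ faces, so a union bound finishes the proof.
\end{proof}

\paragraph{The random partition.}
Suppose that the conclusion of Lemma~\ref{boundary-lem} holds. Define
\[
C_1=\{F_1\leqslant -1\},\qquad C_2=\{F_2\leqslant -1\},\qquad C_3=\{F_3\leqslant 0\}.
\]
These sets are closed by Lemma~\ref{lsc-lem}, and they cover $Z$ by~\eqref{sum-eq}. Since $\varepsilon$ is small compared with $q\lambda^2$, Lemma~\ref{boundary-lem} gives the boundary conditions of the KKM lemma. Pick a common point $z$ by any fixed rule that depends only on the skeleton, the triples and the coins. By~\eqref{sum-eq},
\begin{equation}
\label{balance-eq}
F(z)=e_3-\one .
\end{equation}
Take as parts the kept triangles and the offspring of the broken ones. If there are $k+1-f$ of these, then~\eqref{balance-eq} says that exactly $f$ points of each color remain. They are all bulk points. As the last step, split them into $f$ rainbow triangles uniformly at random. All $k+1$ parts contain $z$ in their convex hulls, so the output is a Tverberg partition.

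\begin{lemma}
\label{probability-lem}
Every partition $\sigma$ is the output with probability at most $(1+3q)/(k!)^2$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a possible output. By~\eqref{balance-eq} it has a single point or two crossing segments among its parts, so it determines $z$. It also determines $f$, the number of its parts with no exceptional point, and $f\geqslant(1-7\lambda)k$. Call a part \emph{special} if it is not a rainbow triangle.

The \emph{record} of a broken triangle lists the triangle, its offspring, and the entry occupied by each private point used in the offspring. The \emph{history} is the set of all records. Together with $\sigma$ it determines the skeleton, because the other parts with exceptional points are the kept triangles. Every record contains a special part, and every special part belongs to exactly one record of the history.

For a record $R$, let $j$ be the number of its offspring and $3j-d$ their total size. Let $b$ be the number of private points they use, and let $a$ be the number of vertices of the triangle that they omit. Then $3j-d=3-a+b$, and $\sum_Rd=2$. If the skeleton has $s$ triangles, then $k-s=f-1+\sum_R(j-1)$.

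The skeleton has probability $((k-s)!/k!)^2$. Each recorded private point is drawn with conditional probability at most $1/k'$. The last step gives the required triangles with probability $1/(f!)^2$. Since $(k-s)!/f!\leqslant f^{-1}\prod_Rk^{j-1}$, the probability of $\sigma$ with a given history is at most
\begin{equation}
\label{history-eq}
\frac{(k/f)^2}{(k!)^2}\prod_R\omega(R),\qquad\text{where }\ \omega(R)=c(R)\,(k/k')^{b}\,k^{1-j-a}.
\end{equation}
Here $c(R)$ bounds the conditional probability that the remaining random choices of the triangle agree with $R$. It is $1$ unless specified below. The omitted vertices can be chosen in at most $k^a$ ways, and $(k/k')^b=1+O(\lambda)$.

Fix a special part $X$. The records whose only offspring is $X$ have total weight at most $(1+O(\lambda))h(X)$, with $h(X)$ as follows.
\begin{enumerate}
\item[(i)] $X$ is a triangle with one exceptional point $p$ and two bulk points of different colors. It comes from a light triangle by Rule~4, and the entries are determined. If $p$ leans toward the color missing from $X$, we call $X$ \emph{leaning} and take $h(X)=1$. Otherwise expose $u'(p)$ after all recorded entries. By Lemma~\ref{bulk-lem}(b), an earlier rule applies with conditional probability at least $q/4$. So we take $c(R)=h(X)=1-q/4$.
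\item[(ii)] $X$ is a triangle with one exceptional point and two bulk points of the same color. It comes from Rule~3, with two choices for the entries and $c(R)=q$. We take $h(X)=1/2\geqslant 2q$.
\item[(iii)] $X$ is a triangle with two exceptional points. It is a term $Y_i$, and its colors determine the coin and the entry. We take $c(R)=h(X)=1/2$.
\item[(iv)] $X$ is a point or a segment. The record is determined up to the omitted vertices, except that a bulk endpoint may also be an entry of $u'(p)$, with $c(R)=q$. We take $h(X)=1+q$.
\end{enumerate}

In a record with $j\in\{2,3\}$ that contains $X$, the other offspring can be chosen in at most $(7\lambda k)^{j-1}$ ways. There are then $O(k^a)$ ways to complete the record. So these records have total weight $O(\lambda)$.

Let $m$ be the number of special parts. To sum over all histories, first choose the records with $j\geqslant 2$. Each of them covers at most three special parts, and $h\geqslant 1/2$. Therefore
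\[
\sum_{\text{histories}}\prod_R\omega(R)\leqslant\prod_X(1+O(\lambda))h(X)\prod_{R:\,j\geqslant 2}(1+8\omega(R))\leqslant e^{O(\lambda m)}\prod_Xh(X).
\]

It remains to show that many special parts have $h(X)<1$. Let $m_1$ be the number of leaning triangles, and let $m_2$ be the number of other special triangles. By Lemma~\ref{acyclic-lem}, some permutation $r$ of $(0,1,2)$ satisfies $\langle r,\ex(X)\rangle\geqslant 1$ for every leaning $X$. Every part satisfies $\langle r,\ex(X)\rangle\geqslant-3$, and by~\eqref{balance-eq} the sum over the special parts is negative. Hence $m_1\leqslant 3(m_2+2)$ and $m\leqslant 4m_2+8$. Now~\eqref{history-eq} gives
\[
(k!)^2\Pr(\sigma)\leqslant (k/f)^2(1+q)^2(1-q/4)^{m_2}e^{O(\lambda)(4m_2+8)}\leqslant 1+3q,
\]
because $\lambda$ is small compared with $q$.
\end{proof}

The construction succeeds with probability $1-o(1)$, so $T(P)\geqslant(1-o(1))(k!)^2/(1+3q)$. As $q$ was arbitrary, we arrive at our main result.

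\begin{theorem}
For every $\delta>0$ and all sufficiently large $k$, every set of $3k+1$ points in the plane has at least $(1-\delta)(k!)^2$ Tverberg partitions.
\end{theorem}

\section{The Center of a Reweighted Point Set}
\label{center-section}

The \emph{depth} of a point $z$ with respect to a measure is the smallest measure of a closed halfplane containing $z$. For a finite set we use the counting measure. The points of maximum depth form a convex set. In this section we find weights on $P$ such that the triangles containing a deepest point use all points of $P$ about equally often. We rely on the following fixed point theorem.

\begin{theorem}[Kakutani, 1941 \cite{Kakutani}]
\label{Kakutani-thr}
Let $K$ be a nonempty compact convex subset of a Euclidean space. If a map with closed graph assigns to each point of $K$ a nonempty convex subset of $K$, then some point belongs to its own image.
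\end{theorem}

The next lemma is the radial construction of~\cite{Birch,BG}, with room to spare.

\begin{lemma}
\label{radial-lem}
Let $R$ be a set of $3m$ points, and let $v\notin R$ be collinear with no two of them. If $v$ has depth at least $m+h$ in $R$, for an integer $h\geqslant 2$, then $R$ has at least $(h/2e)^{2m}$ partitions into triangles that contain $v$.
\end{lemma}
\begin{proof}
Let $p_1,\dots,p_{3m}$ be the radial order around $v$. By the depth of $v$, a step of at most $m+h-1$ positions turns by less than $\pi$. Split $\{1,\dots,m\}$ into intervals of sizes between $h/2$ and $h$. For any two permutations $\alpha,\beta$ that preserve each interval, all triangles $p_ip_{m+\alpha(i)}p_{2m+\beta(i)}$ contain $v$. The bound follows from $b!\geqslant(b/e)^b$.
\end{proof}

Part (b) of the following lemma is a stable version of the count of Boros and F\"uredi~\cite{BF}.

\begin{lemma}
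\label{BF-lem}
Let $\mu$ be a finite mixture of Gaussian distributions in the plane, and let $z$ be a deepest point, of depth $1/3+t$. Consider a triangle with three independent vertices of law $\mu$.
\begin{enumerate}
\item[$(a)$] We have $0\leqslant t\leqslant 1/6$. If $t<1/6$, then three closed halfplanes of measure $1/3+t$ have $z$ on their boundaries, and their inner normals positively span the plane.
\item[$(b)$] The triangle contains $z$ with probability $s\geqslant 2/9+t^2$.
\item[$(c)$] For every halfplane $H$ with $z$ on its boundary, with probability at least $3t^3$ the triangle contains $z$ and has two vertices in $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider the inner normals of the halfplanes of minimum measure at $z$. If they all lay in an open semicircle, a small move of $z$ in the opposite direction would increase its depth, as $\mu$ has positive density. So two or three of them have the origin in their convex hull. Two opposite normals give $t=1/6$. Otherwise three halfplanes cover the plane, and $t\geqslant 0$.

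(b) Let $\phi(\theta)$ be the angular density of $\mu$ around $z$, and let $1/2+g(\theta)$ be the measure of the arc $(\theta,\theta+\pi)$. Put $d\ell=(\phi(\theta)+\phi(\theta+\pi))\,d\theta$. Then $\oint d\ell=2$, $|dg|\leqslant d\ell$, $\phi\,d\theta=(d\ell-dg)/2$, and $g(\theta+\pi)=-g(\theta)$. The triangle misses $z$ exactly when one vertex is followed by both others within an angle $\pi$. Hence
\[
s=1-3\oint(1/2+g)^2\phi\,d\theta=\frac14-\frac32\oint g^2\,d\ell .
\]
We have $|g|\leqslant a$, where $a=1/6-t$. If $a>0$, the three halfplanes of (a) and their complements split the circle into six arcs. On each arc $g$ runs between $-a$ and $a$, so the integral of $(a^2-g^2)\,d\ell$ over it is at least $4a^3/3$. Therefore $\oint g^2d\ell\leqslant 2a^2-8a^3$, and
\[
s\geqslant \tfrac14-3a^2+12a^3=\tfrac29+3t^2(1-4t)\geqslant\tfrac29+t^2 .
\]

(c) Let $H$ be the arc $(0,\pi)$, and choose $\alpha<\beta$ so that $(0,\alpha)$ and $(\beta,\pi)$ have measure $t/2$ each. By the depth of $z$, the arcs $(\alpha+\pi,2\pi)$ and $(\pi,\beta+\pi)$ have measure at least $1/3+t/2$ each. Their union has measure at most $2/3-t$. So their intersection $(\alpha+\pi,\beta+\pi)$ has measure at least $2t$. Every triangle with one vertex in each of $(0,\alpha)$, $(\beta,\pi)$ and this intersection contains $z$. Such triangles have probability at least $6(t/2)^2\cdot 2t=3t^3$.
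\end{proof}

\begin{theorem}
\label{deep-thr}
For every $\varepsilon\in(0,1)$ there is $c>0$ such that, for all sufficiently large $k$, every generic set $P$ of $3k+1$ points that is not $\varepsilon$-clustered has $T(P)\geqslant e^{ck}(k!)^2$.
\end{theorem}

\begin{proof}
Put $t_0=\varepsilon/100$ and $\delta=t_0^3/2$. Choose $\eta>0$ small, then $L$ large, and then $M$ large, each in terms of the previous constants. Then let $k\to\infty$.

Choose $\rho>0$ with two properties. No line passes within distance $\rho$ of three points of $P$. Moreover, any triangles spanned by $P$ that are all within distance $\rho$ of one point have a common point. For $p\in P$, let $\mu_p$ be a Gaussian distribution with mass at most $1/n$ outside the disk of radius $\rho$ around $p$.

\emph{The weights.} For $y\in[-L,L]^P$, let $\mu_y$ be the mixture of the $\mu_p$ with weights proportional to $e^{y_p}$. A sample of $\mu_y$ comes with a \emph{label} $p$. Let $s(z,y)$ be the probability that three independent samples span a triangle containing $z$, and put
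\[
G(z,y)=s(z,y)\Big(\frac1n\sum_pe^{y_p}\Big)^3,\qquad \Phi(z,y)=\log G(z,y)-\frac3n\sum_py_p .
\]
The function $G$ is a polynomial in the $e^{y_p}$ with positive coefficients that are continuous in $z$. So $\Phi$ is continuous, and it is convex in $y$. The deepest points of $\mu_y$ lie within distance $\rho$ of $\conv P$, and depth is continuous in $(z,y)$. By Theorem~\ref{Kakutani-thr}, there is a pair $(z,y)$ such that $z$ is a deepest point of $\mu_y$ and $y$ minimizes $\Phi(z,\cdot)$. Let $1/3+t$ be the depth of $z$. By Jensen's inequality and Lemma~\ref{BF-lem}(b),
\[
\Phi(z,y)\geqslant\log s(z,y)\geqslant\log(2/9+t^2).
\]

Condition three samples on their triangle containing $z$. Let $\Pi$ be the resulting law of their labels, and let $\nu_p$ be the probability that the first label is $p$. Then $\partial\Phi/\partial y_p=3(\nu_p-1/n)$. By minimality, $y_p(\nu_p-1/n)=-L|\nu_p-1/n|$ for every $p$. Convexity gives $0\geqslant\Phi(z,0)\geqslant\Phi(z,y)+3L\sum_p|\nu_p-1/n|$, and so
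\begin{equation}
\label{marginal-eq}
\sum_p|\nu_p-1/n|\leqslant 1/L .
\end{equation}
Moreover, $n^3\Pi(p,p',p'')\leqslant e^{y_p+y_{p'}+y_{p''}}/G(z,y)$. This is at most $5e^{6L}$, and it yields
\begin{equation}
\label{entropy-eq}
\sum\Pi\log(n^3\Pi)\leqslant 3\sum_p\nu_py_p-\log G(z,y)\leqslant-\Phi(z,y)\leqslant-\log(2/9+t^2).
\end{equation}
With conditional probability $1-o(1)$, the three labels are distinct and each sample is within distance $\rho$ of its label. Let $A$ be a halfplane or a sector. Its boundary passes within distance $\rho$ of at most four points of $P$. So~\eqref{marginal-eq} implies
\begin{equation}
\label{transfer-eq}
|P\cap A|/n\geqslant\Pr(\text{the first conditioned sample is in }A)-1/L-o(1).
\end{equation}

\emph{The point $z$ is deep.} Suppose that $t<t_0$, and take the three halfplanes of Lemma~\ref{BF-lem}(a). The part of the plane that they cover twice has measure $3t$. The parts covered once are three alternate sectors, whose interiors surround $z$ when labeled counterclockwise. With conditional probability at least $1-9t/(2/9)\geqslant 1-41t$, no sample is covered twice. In that case each sector has one sample, because each halfplane has at least one. By~\eqref{transfer-eq}, each open sector contains at least $(1/3-14t-1/L-o(1))n\geqslant(1-\varepsilon)k$ points of $P$. Then $P$ is $\varepsilon$-clustered, a contradiction.

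Thus $t\geqslant t_0$. By Lemma~\ref{BF-lem}(c), the first conditioned sample lies in any given halfplane through $z$ with probability at least $1/3+t^3$. By~\eqref{transfer-eq}, $z$ has depth at least $(1/3+\delta)n$ in $P$.

Let $v$ be an extreme point of the intersection of all triangles spanned by $P$ that are within distance $\rho$ of $z$. With $\Pi$-probability $1-o(1)$, the labels form a triangle that contains $v$. A point has depth at least $h$ in $P$ exactly when it lies in the convex hull of every $n-h+1$ points of $P$. Since every triangle containing $z$ contains $v$, the depth of $v$ is also at least $(1/3+\delta)n$.

The point $v$ belongs to $P$ or is the crossing of two segments. Take this point, or these two segments, as parts. The remaining set $R$ has $3m$ points, where $m\in\{k,k-1\}$, and no two of them are collinear with $v$. It remains to count the partitions of $R$ into triangles that contain $v$.

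\emph{Choosing most triangles.} Draw $M$ lines through $v$, avoiding $R$, so that each double wedge contains at most $2n/M$ points of $R$. This splits $R$ into $2M$ sectors. A \emph{type} is a set $J$ of three sectors, from three different double wedges, whose transversal triangles contain $v$. For such sectors, either all transversal triangles contain $v$ or none does. Let $\Pi_J$ be the probability that the labels form a triangle of type $J$. Since $n^3\Pi\leqslant5e^{6L}$ and $M$ is large, $\sum_J\Pi_J\geqslant1-1/L$.

By~\eqref{marginal-eq}, we can decrease the $\Pi_J$ by at most $3/L$ in total, to numbers $\Pi'_J\geqslant0$ with $\sum_{J\ni S}\Pi'_J\leqslant3|S|/n$ for every sector $S$. Put $n_J=\lfloor(1-\eta)k\Pi'_J\rfloor$ and $K=\sum_Jn_J$. Then
\[
(1-\eta-4/L)k-o(k)\leqslant K\leqslant(1-\eta)k,\qquad a_S:=\sum_{J\ni S}n_J\leqslant(1-\eta)|S| .
\]
Let $Q_J=6n^{-3}\prod_{S\in J}|S|$ be the probability of type $J$ under the uniform law on $P^3$. We use $|S|!/(|S|-a_S)!\geqslant(|S|/e)^{a_S}$, Stirling's formula, and $n_J\leqslant k\Pi_J$. The number of families of disjoint triangles, with $n_J$ of each type $J$, is
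\[
\frac{\prod_S|S|!/(|S|-a_S)!}{\prod_Jn_J!}\geqslant e^{-o(k)}\prod_J\Big(\frac{9k^2}{2e^2}\cdot\frac{Q_J}{\Pi_J}\Big)^{n_J}.
\]
Regard all other triples of $P^3$ as one more type, with $n_J=0$. The numbers $x_J=\Pi_J-n_J/k$ lie in $[0,\Pi_J]$, and their sum $\xi$ is in $[\eta,2\eta]$. By the log-sum inequality and~\eqref{entropy-eq},
\[
\sum_J\frac{n_J}{k}\log\frac{\Pi_J}{Q_J}\leqslant\sum_J\Pi_J\log\frac{\Pi_J}{Q_J}+\sum_Jx_J\log\frac{Q_J}{x_J}\leqslant-\log(2/9+t_0^2)+\xi\log\frac1\xi .
\]
So the number of families is at least $(k/e)^{2K}(1+9t_0^2/2)^ke^{-O(\eta\log(1/\eta))k}$.

\emph{Completing the partition.} Each family leaves $3m'$ points of $R$, where $m'=m-K\leqslant(\eta+5/L)k$. At least an $\eta$ fraction of every sector is left. A line through $v$ cuts at most one double wedge, so the depth of $v$ among these points is at least
\[
\eta\big((1/3+\delta)n-4-2n/M\big)\geqslant m'+\lceil\eta\delta k\rceil .
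\]
By Lemma~\ref{radial-lem}, the family can be completed in at least $(\eta\delta k/2e)^{2m'}$ ways. Each partition arises from at most $\binom{m}{m'}=e^{O(\eta\log(1/\eta))k}$ families. Since $K+m'\geqslant k-1$ and $(k!)^2=(k/e)^{2k}e^{o(k)}$, we conclude that
\[
T(P)\geqslant(k!)^2\,(1+9t_0^2/2)^k\,e^{-O(\eta\log(1/(\eta\delta)))k}.
\]
For small enough $\eta$, this is at least $e^{ck}(k!)^2$ with $c=t_0^2$.
\end{proof}

\end{document}
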